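\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\ve}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\TT}{\mathcal{T}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{\bf The exponent of the Kolmogorov entropy for scalar conservation laws in any space dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a scalar conservation law
\[
u_t+\dv_x f(u)=0,\qquad t\geq0,\quad x\in\R^d,
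\]
the growth of the Kolmogorov $\ve$-entropy in $\LL^1_{loc}$ of the set of equibounded entropy solutions at a time $T>0$ is known when $d=1$ and the flux degenerates at most polynomially \cite{DLG,AGN1,AGN3,CDN}.

We determine the exponent of this growth in every dimension and for every smooth flux. The $\ve$-entropy is $\ve^{-\kappa+o(1)}$, where $\kappa$ is computed from the derivatives of $f$; for the multidimensional Burgers equation, $\kappa=d(d+1)/2$. The same argument proves, for smooth fluxes, the Sobolev regularity conjectured by Lions, Perthame and Tadmor.
\end{abstract}

\section{Introduction}

Let $f:\R\to\R^d$ be a $C^\infty$ map, write $a\doteq f'$, and consider the equation
\begin{equation}\label{CL}
u_t+\dv_x f(u)=0,\qquad t\geq 0,\quad x\in\R^d.
\end{equation}
Since shocks appear in finite time, one works with bounded weak solutions that satisfy Kru\v zkov's entropy inequalities. These form a semigroup $(S_t)_{t\geq0}$ on $\LL^\infty(\R^d)$, see \cite{Kr}. Let $D_r$ be the closed ball of radius $r$ centred at the origin of $\R^d$. If two initial data take values in a compact interval $I$, then so do the solutions, and
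\begin{equation}\label{contr}
\|S_tu_0-S_tv_0\|_{\LL^1(D_r)}\leq\|u_0-v_0\|_{\LL^1(D_{r+t\max_I|a|})}.
\end{equation}
When $f$ is sufficiently nonlinear, $S_t$ maps bounded sets to relatively compact subsets of $\LL^1_{loc}$ for $t>0$ \cite{LPT}. Lax \cite{Lax} proposed to measure this effect by the following quantity, which is the number of bits needed to store a solution with a given accuracy.

\begin{definition}
Given a subset $K$ of a metric space $X$, its \emph{$\ve$-entropy} $\HH_\ve(K\,|\,X)\in[0,+\infty]$ is the base-$2$ logarithm of the least number of sets of diameter at most $2\ve$ that cover $K$.
\end{definition}

For $d=1$ and a uniformly convex flux, the $\ve$-entropy of the solution set is of order $1/\ve$. The upper bound is due to De Lellis and Golse \cite{DLG} and the lower bound to Ancona, Glass and Nguyen \cite{AGN1}. In \cite{AGN3} the latter authors removed uniform convexity. In particular, they found the order $\ve^{-m}$ when $f''$ vanishes only at the origin, to order $m-1$. Capuani, Dutta and Nguyen \cite{CDN} extended this upper bound to finitely many polynomial degeneracies, and gave an upper bound for all fluxes without affine parts. Related estimates are available for one-dimensional systems \cite{AGN2}, for numerical schemes \cite{ABC} and for convex Hamilton--Jacobi equations \cite{ACN}.

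The results for conservation laws rest on bounds for the total variation of $u$ or of $a(u)$, or for a generalized variation, and are confined to one space dimension. For $d\geq2$, the only upper bounds we are aware of are those implied by the Sobolev estimates of the kinetic theory. They are far from the correct order, see Remark \ref{rem:LPT}.

The purpose of this paper is to find the correct exponent for all $d$. For a state $c\in\R$ and $1\leq i\leq d$, set
\begin{equation}\label{orders}
m_i(c)\doteq\inf\Big\{l\geq1\ \Big|\ \dim\operatorname{span}\{a'(c),\dots,a^{(l)}(c)\}\geq i\Big\},
\qquad
\kappa(c)\doteq\sum_{i=1}^d m_i(c),
\end{equation}
with $\inf\emptyset=+\infty$. Given $M>0$, let
\[
m\doteq\max_{|c|\leq M}m_d(c),\qquad \kappa_M\doteq\max_{|c|\leq M}\kappa(c).
\]
The maxima exist in $\mathbb N\cup\{+\infty\}$ because each $m_i$ is upper semicontinuous. They are finite exactly under the \textbf{finite type assumption}
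\begin{itemize}
\item[{\bf (FT)}] for every $c\in[-M,M]$, the vectors $a^{(l)}(c)$, $l\geq1$, span $\R^d$.
\end{itemize}
We consider the sets of initial data
\[
\CC_M\doteq\big\{u_0\in\LL^\infty(\R^d)\ \big|\ \|u_0\|_{\LL^\infty}\leq M\big\},
\qquad
\CC_{[L,M]}\doteq\big\{u_0\in\CC_M\ \big|\ \operatorname{Supp}(u_0)\subset D_L\big\}.
\]
For $d=1$ the second one is the class studied in \cite{AGN3}. Our main result is the following.

\begin{theorem}\label{main}
Let $d\geq1$ and $L,M,T,\gamma>0$, and assume {\bf (FT)}. Let $c\in[-M,M]$ be any state, for instance $c=0$, such that
\begin{equation}\label{survive}
T\cdot\max_{0\leq\vartheta\leq1}|a(\vartheta c)-a(c)|<L.
\end{equation}
Then there are constants $\Gamma^\pm>0$ such that, for all small $\ve>0$,
\begin{align}
\frac{\Gamma^-}{\ve^{\kappa_M}}&\leq\HH_\ve\Big(S_T(\CC_M)\ \big|\ \LL^1(D_L)\Big)\leq\frac{\Gamma^+}{\ve^{\kappa_M+\gamma}},\label{est-loc}\\
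\frac{\Gamma^-}{\ve^{\kappa(c)}}&\leq\HH_\ve\Big(S_T(\CC_{[L,M]})\ \big|\ \LL^1(\R^d)\Big)\leq\frac{\Gamma^+}{\ve^{\kappa_M+\gamma}}.\label{est-cpt}
\end{align}
Moreover, for every smooth flux, with or without {\bf (FT)},
\begin{equation}\label{limit}
\lim_{\ve\to0}\frac{\log\HH_\ve\big(S_T(\CC_M)\,|\,\LL^1(D_L)\big)}{\log(1/\ve)}=\kappa_M.
\end{equation}
\end{theorem}

\begin{remark}
For the Burgers equation, $a(u)=(u,u^2,\dots,u^d)$, one has $\kappa\equiv d(d+1)/2$. More generally, if $a(u)=(u^{k_1},\dots,u^{k_d})$ with integers $1\leq k_1<\dots<k_d$, then $\kappa_M=\kappa(0)=k_1+\dots+k_d$. For $d=1$ this is the exponent of \cite{AGN3}.

The exponents in \eqref{est-cpt} match for all $L,T$ whenever $\kappa_M=\kappa(0)$, and for every flux of finite type when $L/T$ is large. A restriction such as \eqref{survive} cannot be dropped. Indeed, solutions with data in $\CC_{[L,M]}$ decay uniformly to zero \cite{Sil}. For large $T$, Theorem \ref{main} applied from time $T/2$ then shows that the exponent is $\kappa(0)$.
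\end{remark}

The proof of the upper bounds also yields a regularity theorem.

\begin{theorem}\label{reg}
Assume {\bf (FT)} and let $0<s<1/m$. Then the entropy solutions with data in $\CC_M$ form a bounded subset of $W^{s,m}_{loc}((0,\infty)\times\R^d)$. For every $T>0$, the set $S_T(\CC_M)$ is bounded in $W^{s,1}_{loc}(\R^d)$.
\end{theorem}

\begin{remark}\label{rem:LPT}
For a smooth flux, $1/m$ is the best exponent $\alpha$ in the nondegeneracy condition
\[
\big|\{\xi\in[-M,M]\ |\ |\omega_0+\omega'\cdot a(\xi)|<\delta\}\big|\leq C\delta^\alpha
\qquad\text{for } |(\omega_0,\omega')|=1,
\]
see \cite{Jun,Sil}. Lions, Perthame and Tadmor \cite{LPT} proved $W^{s,1}_{loc}$ regularity for $s<1/(2m+1)$ and conjectured it for all $s<\alpha$. Improvements under further hypotheses are given in \cite{TT,Jab,GL}, and Junca \cite{Jun} showed that $1/m$ cannot be exceeded; see \cite{CHJ} for recent related work. Theorem \ref{reg} proves the conjecture for smooth fluxes.

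Bounded subsets of $W^{s,1}(D_L)$ have $\ve$-entropy $O(\ve^{-d/s})$. For the Burgers equation, \cite{LPT} therefore gives the exponent $d(2d+1)$, and even Theorem \ref{reg} gives only $d^2$. To reach $d(d+1)/2$ one must use that the directions in which $u$ can oscillate rapidly depend on the value of $u$.
\end{remark}

To prove the upper bounds we cover space-time by ellipsoids on each of which $u$ stays in an interval of states, the shape of the ellipsoid being determined by that interval. Each ellipsoid carries a weight, and we call a solution \emph{tame} if it has covers of arbitrarily small total weight. If the rescaled solution in an ellipsoid is close to a tame one, the ellipsoid can be subdivided so that its weight is halved. It then suffices to count the remaining ellipsoids. This principle lets us pass from each of the following classes to the next, by induction on $d$:
\begin{itemize}
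\item[(a)] solutions that dissipate no entropy;
\item[(b)] solutions that dissipate no Kru\v zkov entropy centred at one of their own values;
\item[(c)] solutions whose $\LL^1$ distance from their translates in one direction is not dissipated;
\item[(d)] all entropy solutions.
\end{itemize}
The inductive hypothesis is used for (c). There the quantiles of $u$ along short segments are again entropy solutions, and they have bounded variation in one direction. The step to (d) uses the sign in the $\LL^1$ contraction principle. Some such input is necessary, since finiteness of the entropy production does not suffice for Theorem \ref{reg} \cite{DW}.

Several ingredients come from earlier work. Anisotropic rescalings of \eqref{CL} are used in \cite{COW,Sil}, blow-up limits are studied in \cite{DOW}, and we rely on Silvestre's De Giorgi estimate \cite{Sil}. Ordered families of solutions, such as our quantiles, underlie Brenier's formulation \cite{Br}. The lower bounds combine oscillating smooth solutions of the kind built in \cite{CJR,Jun} with a counting argument as in \cite{AGN1}.

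We do not obtain the endpoint $\gamma=0$ in Theorem \ref{main}. For $d=1$ it is known from \cite{AGN3,CDN}, and for $d\geq2$ it remains open. Also, the constant $\Gamma^+$ comes from a compactness argument and is not explicit.

Section \ref{sec:not} contains the facts on entropy solutions that we need and describes the ellipsoids. The upper bounds and Theorem \ref{reg} are proved in Section \ref{sec:up}, and the lower bounds in Section \ref{sec:low}.

\section{Notations and preliminaries}\label{sec:not}

We use the following notation:
\begin{itemize}
\item $n=d+1$ and $z=(t,x)\in\R^n$; a vector of $\{0\}\times\R^d$ is called \emph{spatial}, and $e_1,\dots,e_d$ are the spatial coordinate vectors;
\item $B_r$ is the open ball of radius $r$ centred at the origin of $\R^n$, and $|E|$ is the Lebesgue measure of $E$;
\item $u\vee v=\max\{u,v\}$ and $u\wedge v=\min\{u,v\}$;
\item $\phi\in C_c^\infty(B_3)$ is a fixed function with $0\leq\phi\leq1$ and $\phi=1$ on $B_2$;
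\item a \emph{dyadic} number is an element of $\{1,\frac12,\frac14,\dots\}$.
\end{itemize}
Constants $C$ may change from line to line, and never depend on the scales $\tau,\sigma$ introduced below.

In Sections \ref{sec:not} and \ref{sec:up} we map $[-M,M]$ affinely onto $[0,1]$, which does not affect the orders \eqref{orders}. By a \emph{flux} we then mean a $C^\infty$ map $F:[0,1]\to\R^n$ of the form $F(\xi)=(\xi,f(\xi))$, and we put $A\doteq F'=(1,a)$. A flux has \emph{type $k$} if $A(c),A'(c),\dots,A^{(k)}(c)$ span $\R^n$ for every $c\in[0,1]$. The integer $m\geq1$ is fixed, and \emph{all fluxes are assumed to have type $m$}. The case $d=0$ is allowed.

A \emph{solution} in an open set $\Omega\subset\R^n$ is a Borel function $u:\Omega\to[0,1]$ such that, in the sense of distributions,
\[
\dv F(u)=0,\qquad \dv F(u\vee\xi)\leq0\quad\text{for all }\xi\in[0,1].
\]
These are Kru\v zkov's conditions. For two solutions $u,v$ we set
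\[
R[u,v]\doteq-\dv F(u\vee v),
\]
and we call $u$ and $v$ \emph{compatible} if $R[u,v]=0$. Constants are solutions, and $R[u,\xi]$ is the dissipation of the entropy $(u-\xi)_+$. Both being a solution and being compatible are preserved under $\LL^1_{loc}$ limits.

\begin{lemma}\label{lattice}
\begin{itemize}
\item[(i)] $R[u,v]$ is a nonnegative measure, and for $\psi\in C_c^\infty(\Omega)$,
\begin{equation}\label{kato}
R[u,v](\psi)\leq\max|A|\int|u-v|\,|\nabla\psi|\,dz.
\end{equation}
\item[(ii)] The functions obtained from a family of pairwise compatible solutions by finitely many operations $\vee,\wedge$ are pairwise compatible solutions.
\end{itemize}
\end{lemma}

\begin{proof}
Call $u$ a subsolution if $\dv F(u\vee\xi)\leq0$ for all $\xi\in[0,1]$, and a supersolution if $\dv F(u\wedge\xi)\geq0$ for all $\xi\in[0,1]$. We have the identity
\begin{equation}\label{modular}
F(u\vee v)+F(u\wedge v)=F(u)+F(v).
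\end{equation}
Hence, if $\dv F(u)=0$, the notions of subsolution, supersolution and solution coincide. By doubling of variables, the maximum of two subsolutions is a subsolution; see \cite[Lemma 2.2]{Sil}, where this is credited to Lions and Souganidis. Symmetrically, the minimum of two supersolutions is a supersolution. Thus any two solutions satisfy
\begin{equation}\label{signs}
\dv F(u\vee v)\leq0\leq\dv F(u\wedge v).
\end{equation}
Since $R[u,v](\psi)=\int(F(u\vee v)-F(u))\cdot\nabla\psi$, this gives (i).

By \eqref{modular} the two divergences in \eqref{signs} vanish together, and in that case $u\vee v$ and $u\wedge v$ are solutions. Let now $u_1,u_2,u_3$ be pairwise compatible. The function
\[
(u_1\vee u_2)\wedge u_3=(u_1\wedge u_3)\vee(u_2\wedge u_3)
\]
is both a minimum and a maximum of two solutions. By \eqref{signs} its flux has zero divergence, so $u_1\vee u_2$ is compatible with $u_3$. The dual identity gives the same for $u_1\wedge u_2$. Adjoining one function at a time proves (ii).
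\end{proof}

The next lemma is a consequence of the results of \cite{LPT,Sil}. We indicate why they apply uniformly along a convergent sequence of fluxes.

\begin{lemma}\label{compact}
Let $F_j\to F$ in $C^\infty([0,1])$, where $F$ has type $m$, and let $u_j$ be a solution in $B_4$ for the flux $F_j$. Then a subsequence converges in $\LL^1(B_4)$ to a solution $u$ for $F$. If $u$ takes values in a closed interval $J$ a.e.\ in an open set $U$, then along this subsequence $\dist(u_j,J)\to0$ in $\LL^\infty_{loc}(U)$.
\end{lemma}

\begin{proof}
By \cite[Proposition 2.6]{Sil}, for $|\omega|=1$ and large $j$ one has $|\{\xi\,|\,|\omega\cdot F_j'(\xi)|<\delta\}|\leq C\delta^{1/m}$, with $C$ independent of $j$. The constants in the averaging estimates \cite[Proposition 5.1 and Corollary 5.2]{Sil} depend on the flux only through this bound and $\|F_j'\|_{C^1}$. These estimates give, first, a uniform bound on $u_j$ in $W^{s,1}_{loc}$ for some $s>0$, and hence compactness. Second, they give $\theta\in(0,1)$ and $p>2/(1+\theta)$ such that
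\[
\|(u_j-\xi)_+\|_{\LL^p(B_r)}\leq C(r'-r)^{-\theta}\,\|(u_j-\xi)_+\|_{\LL^1(B_{r'})}^{(1+\theta)/2}
\qquad\text{for }\xi\geq0,\quad 1\leq r<r'\leq2.
\]
We now run De Giorgi's iteration as in \cite{Sil}. Given $\lambda\in(0,1)$, let $X_i$ be the integral of $(u_j-\xi-\lambda(1-2^{-i}))_+$ over $B_{1+2^{-i}}$. The inequalities of H\"older and Chebyshev give
\[
X_{i+1}\leq C\lambda^{-1}4^iX_i^{1+\theta'},\qquad\theta'=\tfrac{1+\theta}2-\tfrac1p>0.
\]
So $u_j\leq\xi+\lambda$ a.e.\ in $B_1$ as soon as $X_0$ is below a threshold independent of $j$. The equation is invariant under translations and dilations of $z$, so this applies in every small ball of $U$, with $\xi=\max J$. The bound from below is symmetric.
\end{proof}

We next attach an ellipsoid to each interval of states. For $c\in[0,1]$ and $\sigma\in(0,1]$ define
\[
G_{c,\sigma}\doteq\Big(\sum_{l=1}^m\sigma^{2l}a^{(l)}(c)\otimes a^{(l)}(c)\Big)^{1/2},\qquad
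\Lambda_{c,\sigma}(t,x)\doteq\big(t,\ ta(c)+G_{c,\sigma}x\big),\qquad
E_{c,\sigma}\doteq\Lambda_{c,\sigma}B_1.
\]
The support function of $E_{c,\sigma}$ is
\begin{equation}\label{support}
|\Lambda_{c,\sigma}^{\top}\omega|=\Big(\sum_{l=0}^m\sigma^{2l}|\omega\cdot A^{(l)}(c)|^2\Big)^{1/2}.
\end{equation}
If $J=[c,c+\sigma]\subset[0,1]$, we also write $G_J,\Lambda_J,E_J$, and we define the rescaled flux
\[
F_J(\xi)\doteq\sigma^{-1}\Lambda_J^{-1}\big(F(c+\sigma\xi)-F(c)\big),\qquad\xi\in[0,1].
\]

\begin{lemma}\label{geom}
The following hold with a constant $C$ depending only on $F$.
\begin{itemize}
\item[(i)] If $F$ has type $k\leq m$, then $C^{-1}\sigma^k\,\mathrm{Id}\leq G_{c,\sigma}\leq C\sigma\,\mathrm{Id}$ and $C^{-1}\sigma^kB_1\subset E_{c,\sigma}\subset CB_1$.
\item[(ii)] If $\lambda\geq1$, $|c'-c|\leq\lambda\sigma$ and $\sigma'\leq\lambda\sigma$, then $E_{c',\sigma'}\subset C\lambda^mE_{c,\sigma}$ and $A(c')\in C\lambda^mE_{c,\sigma}$.
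\item[(iii)] The ellipsoid that $F_J$ attaches to an interval $I\subset[0,1]$ is $\Lambda_J^{-1}E_{c+\sigma I}$. The fluxes $F_J$ form a relatively compact subset of $C^\infty([0,1])$, and every element of its closure has type $m$.
\end{itemize}
\end{lemma}

\begin{proof}
The matrix $\sum_{l=1}^ka^{(l)}(c)\otimes a^{(l)}(c)$ is positive definite uniformly in $c$, which gives (i). For $0\leq l\leq m$, Taylor's formula and (i) give
\[
(\sigma')^l|\omega\cdot A^{(l)}(c')|\leq\sum_{i=l}^{m-1}(\lambda\sigma)^i|\omega\cdot A^{(i)}(c)|+C(\lambda\sigma)^m|\omega|\leq C\lambda^m|\Lambda_{c,\sigma}^\top\omega|,
\]
which proves (ii). Finally, $A_J\doteq F_J'$ satisfies
\begin{equation}\label{derAJ}
A_J^{(l)}(\xi)=\sigma^l\Lambda_J^{-1}A^{(l)}(c+\sigma\xi).
\end{equation}
With \eqref{support}, this identifies the ellipsoids of $F_J$. By (ii), the sum $\sum_{l=0}^m|\omega\cdot A_J^{(l)}(\xi)|^2$ lies between $C^{-1}|\omega|^2$ and $C|\omega|^2$. By (i), each derivative of order $l>m$ is also bounded uniformly in $J$. This proves (iii).
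\end{proof}

\begin{definition}
A \emph{cell} is a triple $Q=(z,\tau,J)$ with $z\in\R^n$, $\tau\in(0,1]$ and $J=[c,c+\sigma]\subset[0,1]$, $\sigma>0$. We call $(\tau,\sigma)$ its \emph{scales}, and write $\tau_Q,\sigma_Q,J_Q$ when needed. We set $\lambda Q\doteq z+\lambda\tau E_J$ and identify $Q$ with the open set $1Q$.

The cell is \emph{adapted} to a solution $u$ in $\Omega$ if $4Q\subset\Omega$ and $u\in J$ a.e.\ in $4Q$. It is \emph{standard} if $\tau$ and $\sigma$ are dyadic, $c\in\frac\sigma2\Z$ and $z\in\frac\tau n\Lambda_J\Z^n$.
\end{definition}

For given $\tau$ and $J$, the cells centred on the lattice $\frac\tau n\Lambda_J\Z^n$ cover $\R^n$, and the overlap of the sets $4Q$ is bounded in terms of $n$. If $Q$ is adapted to $u$, then
\[
u_Q(\zeta)\doteq\sigma^{-1}\big(u(z+\tau\Lambda_J\zeta)-c\big)
\]
is a solution in $B_4$ for the flux $F_J$. Define $\phi_Q$ by $\phi_Q(z+\tau\Lambda_J\zeta)=\phi(\zeta)$. For two solutions with values in $J$ on $3Q$, a change of variables gives
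\begin{equation}\label{scaling}
R[u_Q,v_Q](\phi)=\frac{|B_1|\,\tau}{\sigma\,|Q|}\,R[u,v](\phi_Q).
\end{equation}

\begin{lemma}\label{cells}
Let $u$ be a solution in $\Omega$. The following hold with $C$ depending only on $F$.
\begin{itemize}
\item[(i)] Among the adapted standard cells with given scales, at most $C$ of the sets $4Q$ contain any given point.
\item[(ii)] Let $Q=(z,\tau,J)$ be a cell such that $2Q\subset\Omega$ and $\dist(u,J)\leq\sigma$ a.e.\ in $2Q$. Then $Q$ is covered by finitely many adapted standard cells $Q'\subset 2Q$ with
\[
\tau/C\leq\tau_{Q'}\leq\tau/2,\qquad\sigma\leq\sigma_{Q'}\leq12\sigma,\qquad\sum|Q'|\leq C|Q|.
\]
\end{itemize}
\end{lemma}

\begin{proof}
If $Q,Q'$ are adapted and $4Q$ meets $4Q'$, then $J_Q$ meets $J_{Q'}$. So at most five intervals occur at a given point, and (i) follows.

For (ii), the $\sigma$-neighbourhood of $J$ in $[0,1]$ lies in a standard interval $J'$ whose length is the least dyadic number $\geq\min\{6\sigma,1\}$. By Lemma \ref{geom}(ii), $E_{J'}\subset C_1E_J$ for some $C_1\geq1$. Let $\tau'$ be the largest dyadic number $\leq\tau/(5C_1)$, and take the standard cells $Q'=(z',\tau',J')$ that meet $Q$. They satisfy $4Q'\subset2Q$, so they are adapted, and their overlap is bounded.
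\end{proof}

\section{Upper compactness estimates}\label{sec:up}

Given $\alpha\in(0,1)$ and $\beta>0$, define the \emph{weight} of a cell and of a family of cells by
\[
w(Q)\doteq|Q|\,\tau_Q^{\alpha-1}\sigma_Q^\beta,\qquad w(\TT)\doteq\sum_{Q\in\TT}w(Q).
\]
A region where $u$ is smooth has covers of small weight with $\tau$ fixed and $\sigma\to0$. A shock surface has covers of small weight with $\sigma=1$ and $\tau\to0$.

\begin{definition}
A solution $u$ is \emph{tame} in $\Omega$ if, for all $\alpha\in(0,1)$ and $\beta>0$, every compact subset of $\Omega$ has finite covers by adapted cells with arbitrarily small total weight.

An \emph{$N$-resolution} of $u$ over a compact set $K\subset\Omega$ is a family $\TT$ of adapted standard cells with the following property. Every $z\in K$ lies in all the cells of some sequence $Q_0,Q_1,\ldots\in\TT$ whose scales satisfy
\begin{equation}\label{chain}
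\tau_0\geq1/N,\qquad\sigma_0=1,\qquad\tau_i/N\leq\tau_{i+1}\leq\tau_i/2,\qquad\sigma_{i+1}\geq\sigma_i/N.
\end{equation}
\end{definition}

The upper bounds and Theorem \ref{reg} will follow from one statement.

\begin{proposition}\label{key}
Let $d\geq1$, let $F$ be a flux of type $m$, and let $K$ be a compact subset of a bounded open set $\Omega$. For all $\alpha\in(0,1)$ and $\beta>0$ there are $N$ and $C$ such that every solution in $\Omega$ has an $N$-resolution $\TT$ over $K$ with $w(\TT)\leq C$. Moreover, every solution is tame.
\end{proposition}

\subsection{A criterion for coverings of bounded weight}

\begin{definition}
A \emph{defect} for the flux $F$ assigns a number $\delta(u,Q)\in[0,\infty]$ to each solution $u$ and each cell $Q$ adapted to it, subject to the following condition. Whenever
\begin{equation}\label{blowup}
\delta(u_j,Q_j)\to0,\qquad F_{J_{Q_j}}\to F_\infty\ \text{ in }C^\infty,\qquad(u_j)_{Q_j}\to v\ \text{ in }\LL^1(B_4),
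\end{equation}
the limit $v$ is tame in $B_2$ as a solution for $F_\infty$.
\end{definition}

Given a defect, a solution $u$ and $\eta>0$, we denote by $b_\eta(\tau,\sigma)$ the sum of the volumes of the adapted standard cells with scales $(\tau,\sigma)$ such that $\delta(u,Q)>\eta$.

\begin{lemma}\label{multi}
Fix a defect for $F$ and exponents $\alpha,\beta$, and let $K$ be a compact subset of a bounded open set $\Omega$. There are $\eta,N,C>0$ such that every solution $u$ in $\Omega$ has an $N$-resolution $\TT$ over $K$ with
\begin{equation}\label{badsum}
w(\TT)\leq C\Big(1+\sum_{\tau,\sigma\ \mathrm{dyadic}}\tau^{\alpha-1}\sigma^\beta\,b_\eta(\tau,\sigma)\Big).
\end{equation}
If $u$ has a resolution of finite weight for all $K,\alpha,\beta$, then $u$ is tame. In particular this is so when the sum in \eqref{badsum} is finite for all $\alpha,\beta,\eta$.
\end{lemma}

\begin{proof}
{\bf 1.} Call an adapted cell $Q$ \emph{$N$-reducible} if it is covered by finitely many adapted standard cells $Q'$ such that
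\[
\tau_Q/N\leq\tau_{Q'}\leq\tau_Q/2,\qquad\sigma_{Q'}\geq\sigma_Q/N,\qquad\sum w(Q')\leq\tfrac12w(Q).
\]
We claim that there are $\eta$ and $N$ such that $\delta(u,Q)\leq\eta$ implies that $Q$ is $N$-reducible.

Otherwise there are solutions $u_j$ and adapted cells $Q_j=(z_j,\tau_j,J_j)$, $J_j=[c_j,c_j+\sigma_j]$, that are not $j$-reducible and have $\delta(u_j,Q_j)\leq1/j$. By Lemmas \ref{compact} and \ref{geom}(iii) we may assume \eqref{blowup}. Given $\theta>0$, cover $\overline{B_1}$ by finitely many cells $P_i=(\zeta_i,t_i,I_i)$ for $F_\infty$, adapted to $v$ in $B_2$, of total weight less than $\theta$.

Let $P_i^j$ be the same triples, regarded as cells for $F_{J_j}$. Their ellipsoids converge to those of the $P_i$. So for large $j$ the $P^j_i$ cover $\overline{B_1}$, have total weight less than $\theta$, and satisfy $2P_i^j\subset3P_i$. By Lemma \ref{compact}, for large $j$ we also have $\dist((u_j)_{Q_j},I_i)\leq|I_i|$ a.e.\ in $3P_i$.

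By Lemma \ref{geom}(iii), the map $\zeta\mapsto z_j+\tau_j\Lambda_{J_j}\zeta$ sends $P_i^j$ onto the cell
\[
\big(z_j+\tau_j\Lambda_{J_j}\zeta_i,\ \tau_jt_i,\ c_j+\sigma_jI_i\big)
\]
for $F$. This cell has weight $w(Q_j)w(P_i^j)/|B_1|$ and satisfies the hypothesis of Lemma \ref{cells}(ii). That lemma gives a cover of $Q_j$ by adapted standard cells of total weight at most $C\theta\,w(Q_j)$, where $C$ depends only on $F,\alpha,\beta$. Their time scales are at most $\tau_j/2$, and the ratios of their scales to $(\tau_j,\sigma_j)$ are bounded below independently of $j$. Choosing $\theta=1/(2C)$, we find that $Q_j$ is $j$-reducible for large $j$, a contradiction.

\smallskip
{\bf 2.} Fix $u$ and assign \emph{children} to each adapted standard cell $Q=(z,\tau,J)$. If $\delta(u,Q)\leq\eta$, they are the cells of a cover given by Step 1. Otherwise they are the standard cells $(z',\tau/2,J)$ that meet $Q$. These satisfy $4Q'\subset4Q$, so they are adapted, and their total weight is at most $Cw(Q)$.

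Fix a dyadic $\tau_0$ so small that the standard cells with scales $(\tau_0,1)$ meeting $K$ satisfy $4Q\subset\Omega$, and let $\TT_0$ be the family of these cells. Increase $N$ so that $N\geq\max\{2,1/\tau_0\}$. Let $\TT_{i+1}$ be the union of $\TT_0$ and the set of children of cells in $\TT_i$. These are increasing finite sets, in which no cell is counted twice. If $W$ denotes the sum in \eqref{badsum}, then
\[
w(\TT_{i+1})\leq w(\TT_0)+\tfrac12w(\TT_i)+CW.
\]
Therefore $\TT=\bigcup_i\TT_i$ has weight at most $2w(\TT_0)+2CW$. It is an $N$-resolution because each cell is covered by its children.

\smallskip
{\bf 3.} If $\TT$ is a resolution of finite weight, its cells with $\tau_Q\leq\bar\tau$ cover $K$, and their total weight tends to zero with $\bar\tau$. Finite subcovers show that $u$ is tame.
\end{proof}

\subsection{Solutions with no dissipation at their own values}

\begin{lemma}\label{isen}
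If $R[u,\xi]=0$ in $\Omega$ for every $\xi\in[0,1]$, then $u$ is tame.
\end{lemma}

\begin{proof}
Taking the right derivative in $\xi$, we get
\begin{equation}\label{free}
A(\xi)\cdot\nabla\mathbf 1_{\{u>\xi\}}=0\qquad\text{for all }\xi\in[0,1).
\end{equation}
Let $J=[c,c+\sigma]\subset[0,1]$ and $\xi_i=c+i\sigma/(m+1)$ for $0\leq i\leq m$. Taylor's formula and the equivalence of norms on polynomials of degree at most $m$ give
\[
|\Lambda_J^\top\omega|\leq C\max_i|\omega\cdot A(\xi_i)|+C\sigma^{m+1}|\omega|.
\]
For small $\sigma$ the last term can be absorbed, by Lemma \ref{geom}(i). By duality, each $h\in\tau E_J$ can then be written as $h=\sum_it_iA(\xi_i)$ with $\sum|t_i|\leq C\tau$.

Let $K'\subset\Omega$ be a compact neighbourhood of a compact set $K$, and fix $\tau_1$ small in terms of $K'$, $\Omega$ and $F$. Travel from $z$ to $z+h$ along the segments $t_iA(\xi_i)$, once in decreasing and once in increasing order of $i$. By \eqref{free}, for each $h\in\tau_1E_J$ and a.e.\ $z\in K'$,
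\[
u(z)\geq c+\sigma\ \Longrightarrow\ u(z+h)>c,\qquad\quad
u(z)\leq c\ \Longrightarrow\ u(z+h)<c+\sigma.
\]
Now divide $[0,1]$ into intervals of small dyadic length $\sigma$, and apply these implications to the neighbours of an interval $J$ containing $u(z)$. By Lemma \ref{geom}(ii) and Fubini's theorem, there is $\tau_2>0$, independent of $\sigma$, such that a.e.\ $z\in K'$ is the centre of a cell $(z,\tau_2,J)$ satisfying the hypothesis of Lemma \ref{cells}(ii). These cells have finitely many shapes and their centres are dense near $K$, so they cover $K$.

Thus $K$ is covered by adapted standard cells with scales comparable to $(\tau_2,\sigma)$, lying in a fixed bounded set. By Lemma \ref{cells}(i) their total weight is at most $C\sigma^\beta$, which tends to zero with $\sigma$.
\end{proof}

\begin{lemma}\label{own}
Suppose that for a.e.\ $z\in\Omega$ the constant $\xi=u(z)$ satisfies $R[u,\xi]=0$ in $\Omega$. Then $u$ is tame.
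\end{lemma}

\begin{proof}
Set
\[
\delta(u,Q)\doteq\int_0^1R[u_Q,\xi](\phi)\,d\xi=\frac{|B_1|\,\tau}{\sigma^2|Q|}\int_JR[u,\xi](\phi_Q)\,d\xi.
\]
A limit $v$ as in \eqref{blowup} has $R[v,\xi]=0$ in $B_2$ for a.e.\ $\xi$, and by continuity for all $\xi$. So $\delta$ is a defect, by Lemma \ref{isen}.

It is enough to prove tameness in each open $\Omega'\Subset\Omega$. Take $\psi\in C_c^\infty(\Omega)$ with $\psi\geq\mathbf 1_{\Omega'}$. The function $g(\xi)\doteq R[u,\xi](\psi)$ is nonnegative and Lipschitz, and vanishes at $0$ and $1$. Extend it by zero to $\R$. For a.e.\ $\xi\in(0,1)$,
\[
g'(\xi)=\int\mathbf 1_{\{u\leq\xi\}}\,A(\xi)\cdot\nabla\psi\,dz.
\]
The integrand has total variation in $\xi$ at most $C|\nabla\psi|$, so $g''$ is a finite measure on $\R$.

By hypothesis, the interval $J$ of an adapted cell contains a zero $\xi_0$ of $g$. Since $g\geq0$, we have $g'(\xi_0-)\leq0\leq g'(\xi_0+)$. Hence $|g'|\leq|g''|(J)$ a.e.\ in the closed interval $J$, and
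\[
\int_Jg\,d\xi\leq\sigma^2|g''|(J).
\]
The standard cells adapted in $\Omega'$ with given $\tau$ and $J$ satisfy $\sum\phi_Q\leq C\psi$. Summing over them and then over $J$, we obtain
\[
\eta\,b_\eta(\tau,\sigma)\leq\sum_Q|Q|\,\delta(u,Q)\leq C\tau\sum_J|g''|(J)\leq C\tau.
\]
The sum in \eqref{badsum} is therefore finite, and Lemma \ref{multi} applies.
\end{proof}

\subsection{Solutions compatible with their translates in one direction}

In this subsection $d\geq1$, and we make the inductive hypothesis
\begin{itemize}
\item[{\bf (I)}] in $d-1$ space dimensions, every solution for every flux of type $m$ is tame.
\end{itemize}
We first estimate how often a solution with bounded variation in one direction fails to be nearly constant on an ellipsoid.

\begin{lemma}\label{BV}
Assume {\bf (I)}. Fix a spatial unit vector $e$, numbers $\gamma,\lambda\in(0,1)$, and a compact subset $K$ of a bounded open set $\Omega$. For a solution $u$ in $\Omega$, let $Z(u;\tau,\sigma)$ be the set of $z\in K$ such that $|u-u(z)|>\lambda\sigma$ on a subset of positive measure of $\Omega\cap(z+\tau E_{u(z),\sigma})$. Then
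\[
|Z(u;\tau,\sigma)|\leq C\big(1+|\partial_eu|(\Omega)\big)\,\tau^{1-\gamma}\sigma^{-\gamma}
\qquad\text{for all }\tau>0,\ \sigma\in(0,1],
\]
with $C$ independent of $u$.
\end{lemma}

\begin{proof}
{\bf 1.} Let $v$ be a solution in $B_4$, for any flux $F$ of type $m$, which is constant in a spatial direction. We show that it is tame in $B_2$. After a rotation in $x$ we have $v=\tilde v\circ\pi$, where $\pi$ deletes the last coordinate. The function $\tilde v$ is a solution for $\pi F$, which has type $m$, so it is tame by {\bf (I)}. By \eqref{support} the ellipsoids of $\pi F$ are the sets $\pi E_J$.

Given a compact $K'\subset B_2$, fix $\theta\in(0,1/5)$ with $K'+5\theta E_J\subset B_2$ for all $J$. Cover $\pi K'$ by cells $\tilde Q=(\tilde z,\tau,J)$ adapted to $\tilde v$. For each of them, take the cells $Q=(z,\theta\tau,J)$ with $z\in\frac{\theta\tau}n\Lambda_J\Z^n$ that meet $K'\cap\pi^{-1}\tilde Q$. They satisfy $4Q\subset B_2\cap\pi^{-1}(2\tilde Q)$. So they are adapted to $v$, their total volume is at most $C|\tilde Q|$, and their total weight is at most $C\theta^{-1}w(\tilde Q)$. Since $\sum w(\tilde Q)$ can be made arbitrarily small, $v$ is tame.

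\smallskip
{\bf 2.} Set $\delta(u,Q)\doteq\tau\,|\partial_eu|(4Q)/|Q|$. The unit vector $e_J=\Lambda_J^{-1}e/|\Lambda_J^{-1}e|$ is spatial, and $\sigma|\Lambda_J^{-1}e|\geq1/C$ by Lemma \ref{geom}(i). Hence
\[
|\partial_{e_J}u_Q|(B_4)=\frac{|B_1|\,\delta(u,Q)}{\sigma|\Lambda_J^{-1}e|}\leq C\delta(u,Q).
\]
A limit as in \eqref{blowup} is therefore constant in some spatial direction, and by Step 1, $\delta$ is a defect. By Lemma \ref{cells}(i), $\eta\,b_\eta(\tau,\sigma)\leq C\tau|\partial_eu|(\Omega)$. Lemma \ref{multi} with $\alpha=\beta=\gamma$ now gives an $N$-resolution over $K$ with
\begin{equation}\label{wBV}
w(\TT)\leq C\big(1+|\partial_eu|(\Omega)\big).
\end{equation}

{\bf 3.} By Lemma \ref{geom}(ii) there is $C_1$ such that $E_{\xi,\sigma}\subset C_1E_J$ whenever $\xi\in J$ and $|J|\geq\lambda\sigma/N$. We may assume $C_1\tau\leq1/N$, since otherwise the bound $|Z|\leq|K|$ suffices. For $z\in K$, let $Q$ be the first cell of its sequence \eqref{chain} for which $\sigma_Q\leq\lambda\sigma$ or $\tau_Q<C_1\tau$. Then $\sigma_Q\geq\lambda\sigma/N$. As $\TT$ is countable, $u(z)\in J_Q$ for all $z$ outside a null set.

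If $\tau_Q\geq C_1\tau$, then $\sigma_Q\leq\lambda\sigma$ and $z+\tau E_{u(z),\sigma}\subset2Q$, so $z\notin Z(u;\tau,\sigma)$. Thus, up to a null set, $Z(u;\tau,\sigma)$ is covered by cells of $\TT$ with $\tau_Q<C_1\tau$ and $\sigma_Q\geq\lambda\sigma/N$. These satisfy $|Q|\leq C\tau^{1-\gamma}\sigma^{-\gamma}w(Q)$, and \eqref{wBV} concludes the proof.
\end{proof}

\begin{lemma}\label{quant}
Assume {\bf (I)}. Let $u$ be a solution in $B_4$ and $y$ a spatial vector with $0<|y|\leq1$. If $u$ and $u(\cdot+\vartheta y)$ are compatible in $B_2$ for all $\vartheta\in[0,1]$, then $u$ is tame in $B_2$.
\end{lemma}

\begin{proof}
Let $e=y/|y|$ and take concentric balls $U\Subset U_1\Subset U_2\Subset B_2$. It suffices to prove tameness in $U$. Fix $r\in(0,|y|)$ with $U+B_{2r}\subset U_1$ and $U_2+B_{2r}\subset B_2$. The translates $u^h\doteq u(\cdot+he)$, $0\leq h\leq r$, are pairwise compatible in $U_2$.

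\smallskip
{\bf 1.} For each $z$, let $p\mapsto q_p(z)$ be the left continuous nondecreasing rearrangement of $p\mapsto u^{pr}(z)$ on $(0,1)$. This is a Borel function of $(p,z)$. We claim that for a.e.\ $p$, the function $q_p$ is a solution in $U_2$ compatible with every $u^h$, and that
\begin{equation}\label{qBV}
\int_0^1|\partial_eq_p|(U_2)\,dp\leq|U_2|/r.
\end{equation}

Let $q^j_p(z)$ be the rearrangement of $p\mapsto u^{\lceil pj\rceil r/j}(z)$. It is the $\lceil pj\rceil$-th smallest of the numbers $u^{r/j}(z),\dots,u^r(z)$, and so it is obtained from them by the operations $\vee,\wedge$. By Lemma \ref{lattice}(ii), $q_p^j$ is a solution compatible with every $u^h$. Rearrangement is a contraction in $\LL^1(0,1)$ and translations are continuous in $\LL^1$, so $q^j\to q$ in $\LL^1((0,1)\times U_2)$. Along a subsequence, $q_p^j\to q_p$ in $\LL^1(U_2)$ for a.e.\ $p$. This proves the first assertion.

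When $z$ is replaced by $z+he$ with $0<h<r$, only a fraction $h/r$ of the segment $z+[0,r]e$ changes. By the same contraction property,
\[
\int_0^1|q_p(z+he)-q_p(z)|\,dp\leq h/r.
\]
Integrating over $U_2$, dividing by $h$ and using Fatou's lemma as $h\to0$, we get \eqref{qBV}.

\smallskip
{\bf 2.} Define
\[
\delta(u,Q)\doteq\int_{B_4}R[u_Q,u_Q(\zeta)](\phi)\,d\zeta
=\iint_{B_4\times B_4} F_J\big(u_Q(\zeta')\vee u_Q(\zeta)\big)\cdot\nabla\phi(\zeta')\,d\zeta'd\zeta.
\]
The last expression passes to the limit in \eqref{blowup}, so $\delta$ is a defect by Lemma \ref{own}. For $\xi\in J$ put
\[
\mu_Q(\xi)\doteq\frac{\tau}{\sigma|Q|}R[u,\xi](\phi_Q),
\qquad\text{so that}\qquad
\delta(u,Q)=\frac{|B_1|^2}{|Q|}\int_{4Q}\mu_Q(u(z))\,dz
\]
by \eqref{scaling}. If $v$ is a solution in $4Q$ compatible with $u$, then
\[
R[u,\xi](\phi_Q)=\int\big(F(u\vee\xi)-F(u\vee v)\big)\cdot\nabla\phi_Q\,dz.
\]
By Lemma \ref{geom}(ii), $|A(\xi')\cdot\nabla\phi_Q|\leq C/\tau$ when $\dist(\xi',J)\leq\sigma$. So there is $C_0$ such that, for any such $v$, any $\xi\in J$ and any $\lambda\in(0,1]$,
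\begin{equation}\label{transp}
|v-\xi|\leq\lambda\sigma\ \text{ a.e.\ in }4Q\qquad\Longrightarrow\qquad\mu_Q(\xi)\leq C_0\lambda.
\end{equation}
Taking $v=u$ and $\lambda=1$ shows that $\mu_Q\leq C_0$ on $J$.

\smallskip
{\bf 3.} Fix $\gamma,\lambda\in(0,1)$ and dyadic $\tau,\sigma$. Let $\mathcal Q$ be the finite family of standard cells with scales $(\tau,\sigma)$ that are adapted to $u$ in $U$. For $Q\in\mathcal Q$ and $z\in U_1$ define the Borel sets
\begin{gather*}
\Sigma_Q\doteq\{\xi\in J_Q\ |\ \mu_Q(\xi)>C_0\lambda\},\qquad
X\doteq\bigcup_{Q\in\mathcal Q}\{z'\in4Q\ |\ u(z')\in\Sigma_Q\},\\
\Sigma(z)\doteq\bigcup\big\{\Sigma_Q\ \big|\ Q\in\mathcal Q,\ \ 4Q\text{ meets }z+[0,r]e\big\}.
\end{gather*}
Let $p$ be as in Step 1, and suppose that $\xi=q_p(z)$ belongs to $\Sigma(z)$. Choose $Q$ and $h\in[0,r]$ with $\xi\in\Sigma_Q$ and $z+he\in4Q$. By Lemma \ref{geom}(ii),
\[
4Q-he\ \subset\ U_1\cap(z+8\tau E_{J_Q})\ \subset\ z+C_1\tau E_{\xi,\sigma}.
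\]
The function $v=q_p(\cdot-he)$ is a solution in $4Q$ compatible with $u$. Since $\mu_Q(\xi)>C_0\lambda$, it must violate the premise of \eqref{transp}. Therefore
\[
q_p(z)\in\Sigma(z)\qquad\Longrightarrow\qquad z\in Z(q_p;C_1\tau,\sigma),
\]
where $Z$ is the set of Lemma \ref{BV} with $\Omega=U_2$ and $K=\overline{U_1}$. The condition on the right is measurable in $(p,z)$ by Fubini's theorem.

Now use that $X\subset U$, and that $p\mapsto u^{pr}(z)$ and $p\mapsto q_p(z)$ have the same distribution. With Lemma \ref{BV} and \eqref{qBV}, we find
\begin{align*}
|X|&=\int_{U_1}\big|\{p\ |\ z+pre\in X\}\big|\,dz
\leq\int_{U_1}\big|\{p\ |\ u^{pr}(z)\in\Sigma(z)\}\big|\,dz\\
&=\int_{U_1}\big|\{p\ |\ q_p(z)\in\Sigma(z)\}\big|\,dz
\leq\int_0^1|Z(q_p;C_1\tau,\sigma)|\,dp\ \leq\ C_{\gamma,\lambda}\,\tau^{1-\gamma}\sigma^{-\gamma}.
\end{align*}

{\bf 4.} By Step 2, every $Q\in\mathcal Q$ satisfies
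\[
\delta(u,Q)\leq C_2\Big(\lambda+\frac{|X\cap4Q|}{|Q|}\Big),
\]
with $C_2$ independent of $\lambda$. Given $\alpha,\beta,\eta$, choose $\lambda<\eta/(2C_2)$ and $\gamma<\min\{\alpha,\beta\}$. Then $\delta(u,Q)>\eta$ forces $|Q|\leq2C_2\eta^{-1}|X\cap4Q|$. By Lemma \ref{cells}(i),
\[
b_\eta(\tau,\sigma)\leq C|X|\leq C\tau^{1-\gamma}\sigma^{-\gamma}.
\]
The sum in \eqref{badsum} converges, so $u$ is tame in $U$.
\end{proof}

\subsection{General entropy solutions}

We need one more observation: a resolution controls the increments of the solution.

\begin{lemma}\label{incr}
Let $F$ have type $k\leq m$, and let $\TT$ be an $N$-resolution of $u$ over $K$. There is $C$, depending only on $F$, such that for all $h\in\R^n$ with $0<|h|<1/(CN)$,
\begin{equation}\label{besov}
\int_K|u(z+h)-u(z)|^{k+\beta}\,dz\leq C\,w(\TT)\,|h|^{1-\alpha}.
\end{equation}
Here the constant may also be taken to depend on $N$, with $C=C(F)N^{k+1}$.
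\end{lemma}

\begin{proof}
Let $C_1$ be the constant of Lemma \ref{geom}(i), and set $C=C_1N^{k+1}$ and $\rho=C|h|<1/N$. By \eqref{chain}, each $z\in K$ lies in a cell $Q\in\TT$ with $\rho N^{-k-1}\leq\tau_Q\sigma_Q^k\leq\rho$. For such a cell $Q+h\subset2Q$, so $|u(\cdot+h)-u|\leq\sigma_Q$ a.e.\ in $Q$. Moreover
\[
|Q|\,\sigma_Q^{k+\beta}=w(Q)\,\tau_Q^{1-\alpha}\sigma_Q^k\leq w(Q)\,\rho^{1-\alpha}.
\]
Summing over these cells gives \eqref{besov}.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{key}]
We argue by induction on $d$. When $d=0$, solutions are locally constant and $E_J=(-1,1)$ for all $J$; letting $\sigma\to0$ shows that they are tame. So let $d\geq1$ and assume {\bf (I)}.

Within this step we use a second induction, on the type. No flux has type $0$. Let $F$ have type $k$, with $1\leq k\leq m$, and assume that all solutions for fluxes of type $k-1$ are tame.

\smallskip
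{\bf 1.} By Lemma \ref{geom}(i) there is $c_0\in(0,1]$ such that the spatial vectors
\[
y_{J,i}\doteq c_0\,\sigma^k\Lambda_J^{-1}e_i,\qquad i=1,\dots,d,
\]
have length at most $1$. We claim that
\[
\delta(u,Q)\doteq\sum_{i=1}^d\int_0^1R\big[u_Q,\,u_Q(\cdot+\vartheta y_{J,i})\big](\phi)\,d\vartheta
\]
is a defect. Assume \eqref{blowup}, write $J_j=J_{Q_j}$ and $\sigma_j=|J_j|$, and pass to a subsequence such that $y_{J_j,i}\to y_i$ for each $i$.

Suppose that some $y_i$ is nonzero. Then $v$ is compatible with $v(\cdot+\vartheta y_i)$ in $B_2$ for a.e.\ $\vartheta\in[0,1]$, and by continuity for all such $\vartheta$. So $v$ is tame by Lemma \ref{quant}.

If all the $y_i$ vanish, then $\sigma_j^kG_{J_j}^{-1}\to0$. By \eqref{derAJ} the $k$-th derivative of $F_\infty'$ vanishes identically. Since $F_\infty$ has type $m$, it must have type $k-1$, and $v$ is tame by the second induction. This proves the claim.

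\smallskip
{\bf 2.} Call $s\in[0,1/k]$ \emph{admissible} if, for every compact subset $K$ of a bounded open set $\Omega$, there is $C$ such that all solutions in $\Omega$ for the flux $F$ satisfy
\[
\int_K|u(z+h)-u(z)|\,dz\leq C|h|^s\qquad\text{for }0<|h|<1/C.
\]
Clearly $0$ is admissible. We show that if $s$ is admissible, then resolutions of uniformly bounded weight exist for all $\alpha\in(0,1)$ and all $\beta>1-ks$.

Take an open set $\Omega'$ with $K\subset\Omega'\Subset\Omega$, and $\psi\in C_c^\infty(\Omega)$ with $\psi\geq\mathbf 1_{\Omega'}$. The translation of $u_Q$ by $\vartheta y_{J,i}$ corresponds to the translation of $u$ by
\[
h_{\vartheta,i}=\vartheta c_0\tau\sigma^ke_i.
\]
This vector is the same for all cells with scales $(\tau,\sigma)$. Sum over the standard cells with these scales that are adapted in $\Omega'$. By \eqref{scaling}, Lemma \ref{cells}(i) and Lemma \ref{lattice}(i), for $\tau\sigma^k$ small enough,
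\[
\eta\,b_\eta(\tau,\sigma)\leq C\,\frac\tau\sigma\sum_{i=1}^d\int_0^1R\big[u,u(\cdot+h_{\vartheta,i})\big](\psi)\,d\vartheta
\leq C\,\frac\tau\sigma\,(\tau\sigma^k)^s.
\]
For the finitely many remaining pairs $(\tau,\sigma)$ we have $b_\eta\leq C|\Omega|$. The sum in \eqref{badsum} is thus at most $C\sum\tau^{\alpha+s}\sigma^{\beta+ks-1}<\infty$, uniformly in $u$. Lemma \ref{multi} gives the required resolutions.

\smallskip
{\bf 3.} Let $s$ be admissible. By Step 2, Lemma \ref{incr} and H\"older's inequality, $(1-\alpha)/(k+\beta)$ is admissible for all $\alpha\in(0,1)$ and $\beta>1-ks$. Hence the supremum $s_*\leq1/k$ of the admissible exponents satisfies
\[
s_*\geq\frac1{k+1-ks_*},\qquad\text{that is,}\qquad(1-ks_*)(1-s_*)\leq0.
\]
It follows that $s_*=1/k$. So Step 2 applies to every $\beta>0$. By the last part of Lemma \ref{multi} all solutions for $F$ are tame, and both inductions are complete.
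\end{proof}

For the last two proofs of this section, let
\[
K\doteq[T/2,T]\times D_{L+T\max|a|},
\]
where the maximum is over the interval of states, and let $\Omega\Subset(0,\infty)\times\R^d$ be a neighbourhood of $K$. Apply \eqref{contr} from time $t$ to time $T$ and average over $t\in[T/2,T]$. For any two solutions with data in $\CC_M$ this gives
\begin{equation}\label{slice}
\|u(T)-v(T)\|_{\LL^1(D_L)}\leq\frac2T\,\|u-v\|_{\LL^1(K)}.
\end{equation}

\begin{proof}[\bf Proof of Theorem \ref{reg}]
Use Proposition \ref{key}, Lemma \ref{incr} with $k=m$, and H\"older's inequality. On any compact $K'\subset(0,\infty)\times\R^d$ they give, for small $h$ and uniformly in $u$,
\[
\|u(\cdot+h)-u\|_{\LL^m(K')}\leq C|h|^{(1-\alpha)/(m+\beta)}.
\]
For small $\alpha,\beta$ the exponent exceeds $s$, which gives the bound in $W^{s,m}_{loc}$. The bound at time $T$ follows from \eqref{slice}, with $v$ a spatial translate of $u$.
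\end{proof}

\begin{proof}[\bf Proof of the upper bounds in \eqref{est-loc}, \eqref{est-cpt} of Theorem \ref{main}]
By finite speed of propagation, the elements of $S_T(\CC_{[L,M]})$ are supported in a fixed ball. So it is enough to prove \eqref{est-loc} for every $L$.

\smallskip
{\bf 1.} By the Cauchy--Binet formula,
\[
(\det G_{c,\sigma})^2=\sum_{1\leq l_1<\dots<l_d\leq m}\sigma^{2(l_1+\dots+l_d)}\det\big(a^{(l_1)}(c),\dots,a^{(l_d)}(c)\big)^2.
\]
Keep only the terms with $l_1+\dots+l_d\leq\kappa_M$. The sum of the corresponding squared determinants is continuous in $c$. It is positive, because it contains the term $l_i=m_i(c)$. Hence $\det G_{c,\sigma}\geq\sigma^{\kappa_M}/C$. Since $\kappa_M\geq d$, every cell satisfies
\begin{equation}\label{volume}
|Q|/\tau_Q=|B_1|\,\tau_Q^d\det G_{J_Q}\geq(\tau_Q\sigma_Q)^{\kappa_M}/C.
\end{equation}

{\bf 2.} Take $\beta=\alpha$, and for each solution $u$ with data in $\CC_M$ fix a resolution over $K$ given by Proposition \ref{key}. For $0<\rho<1/N$, let $\TT_\rho(u)$ consist of its cells with
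\[
\rho/N^2\leq\tau_Q\sigma_Q\leq\rho.
\]
By \eqref{chain} they cover $K$. Since $w(Q)=(\tau_Q\sigma_Q)^\alpha|Q|/\tau_Q$, the sum of $|Q|/\tau_Q$ over $\TT_\rho(u)$ is at most $C\rho^{-\alpha}$. Together with \eqref{volume}, this gives
\begin{equation}\label{count}
\#\TT_\rho(u)\leq C\rho^{-\kappa_M-\alpha},\qquad\qquad\sum_{Q\in\TT_\rho(u)}\sigma_Q|Q|\leq C\rho^{1-\alpha}.
\end{equation}

{\bf 3.} The number of standard cells contained in $\Omega$ with $\tau_Q\sigma_Q\geq\rho/N^2$ is at most $C\rho^{-C}$. Group the solutions according to the family $\TT_\rho(u)$. By \eqref{count}, for small $\rho$ the logarithm of the number of groups is at most $C\rho^{-\kappa_M-\alpha}\log(1/\rho)$.

Two solutions of the same group both take values in $J_Q$ on each cell $Q$ of their common family. By \eqref{count} and \eqref{slice}, their distance in $\LL^1(D_L)$ at time $T$ is at most $C_1\rho^{1-\alpha}$. Choosing $\rho$ with $C_1\rho^{1-\alpha}=\ve$, we obtain
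\[
\HH_\ve\Big(S_T(\CC_M)\ \big|\ \LL^1(D_L)\Big)\leq C\,\ve^{-\frac{\kappa_M+\alpha}{1-\alpha}}\log\frac1\ve.
\]
For $\alpha$ small in terms of $\gamma$, this is the required bound.
\end{proof}

\section{Lower compactness estimates}\label{sec:low}

We return to the original range of states $[-M,M]$, and do not assume {\bf (FT)}. The lower bounds come from small bumps on a constant state that evolve without interacting and without forming shocks.

\begin{lemma}\label{bumps}
Let $c\in[-M,M]$ and $r,T>0$. Let $k_1,\dots,k_d$ be integers with $1\leq k_i\leq m_i(c)$, and put $k=k_1+\dots+k_d$. There is $c_1>0$ with the following property. For each small $\sigma>0$ there are at least $\exp(c_1\sigma^{-k})$ initial data in $\CC_M$, equal to $c$ outside $D_r$ and within $\sigma$ of $c$ everywhere, whose images under $S_T$ have mutual distances at least $c_1\sigma$ in $\LL^1(D_r+Ta(c))$.
\end{lemma}

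\begin{proof}
{\bf 1.} By \eqref{orders} we can choose orthonormal coordinates in $\R^d$ such that the $i$-th component of $a^{(l)}(c)$ vanishes for $1\leq l<m_i(c)$. Then
\begin{equation}\label{flat}
|a_i'(\xi)|\leq C\sigma^{k_i-1}\qquad\text{for }|\xi-c|\leq\sigma.
\end{equation}
Tile $\R^d$ by boxes with sides $\sigma^{k_1},\dots,\sigma^{k_d}$, and let $P_1,\dots,P_\ell$ be those contained in $D_r$. For small $\sigma$ we have $\ell\geq\sigma^{-k}/C$. Fix a nonzero $\psi\in C_c^\infty((\frac14,\frac34)^d)$ with $0\leq\psi\leq1$, and let $\psi_\nu$ be its rescaled copy in $P_\nu$. For $\iota\in\{0,1\}^\ell$ and a small $\theta\in(0,1)$ to be fixed, set
\[
u_0^\iota\doteq c\pm\theta\sigma\sum_{\nu=1}^\ell\iota_\nu\psi_\nu,
\]
with a fixed sign chosen so that the values lie in $[-M,M]$.

\smallskip
{\bf 2.} Let $\Phi_t(x)\doteq x+t\big(a(u_0^\iota(x))-a(c)\big)$ for $0\leq t\leq T$. By \eqref{flat}, in the coordinates $x_i/\sigma^{k_i}$ both the supremum norm and the Lipschitz constant of $\Phi_t-\mathrm{id}$ are at most $CT\theta$. Fix $\theta$ so that $CT\theta\leq1/4$. Then $\Phi_t$ is a diffeomorphism that maps each box onto itself, with Jacobian at least $(3/4)^d$. By the method of characteristics, the formula
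\[
u^\iota\big(t,\Phi_t(x)+ta(c)\big)=u_0^\iota(x)
\]
defines a smooth solution on $[0,T]$, which is therefore the entropy solution.

On $P_\nu+Ta(c)$, the function $u^\iota(T)-c$ vanishes if $\iota_\nu=0$, and has $\LL^1$ norm at least $\sigma^{1+k}/C$ if $\iota_\nu=1$. Consequently
\begin{equation}\label{hamming}
\|S_Tu_0^\iota-S_Tu_0^{\iota'}\|_{\LL^1(D_r+Ta(c))}\geq C^{-1}\sigma^{1+k}\,\#\{\nu\ |\ \iota_\nu\neq\iota'_\nu\}.
\end{equation}

{\bf 3.} By Hoeffding's inequality, at most $2^\ell e^{-\ell/8}$ elements of $\{0,1\}^\ell$ differ from a given one in fewer than $\ell/4$ places. So a maximal set of elements that pairwise differ in at least $\ell/4$ places has at least $e^{\ell/8}$ members. With \eqref{hamming}, this proves the lemma.
\end{proof}

\begin{proof}[\bf Proof of the lower bounds in \eqref{est-loc}, \eqref{est-cpt} and of \eqref{limit}]
Apply Lemma \ref{bumps} with $r=L$ and $\sigma=3\ve/c_1$, and translate the data by $-Ta(c)$. A set of diameter at most $2\ve$ in $\LL^1(D_L)$ contains at most one of the resulting solutions at time $T$. Hence
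\begin{equation}\label{lower}
\HH_\ve\Big(S_T(\CC_M)\ \big|\ \LL^1(D_L)\Big)\geq\ve^{-k}/C.
\end{equation}
Under {\bf (FT)}, take a state $c$ with $\kappa(c)=\kappa_M$ and $k_i=m_i(c)$. This gives the lower bound in \eqref{est-loc}, and \eqref{limit} follows. If {\bf (FT)} fails, then $m_d(c)=\infty$ for some $c$. In that case \eqref{lower} holds for arbitrarily large $k$, and the limit in \eqref{limit} is $+\infty=\kappa_M$.

Finally, let $c$ satisfy \eqref{survive}, and choose $r>0$ with
\[
r+T\max_{0\leq\vartheta\leq1}|a(\vartheta c)-a(c)|<L.
\]
Apply Lemma \ref{bumps} with $k_i=m_i(c)$, and multiply the data by $\mathbf 1_{D_L}$, so that they belong to $\CC_{[L,M]}$. All the values involved lie within $\sigma$ of the interval with endpoints $0$ and $c$. Apply \eqref{contr} in the frame moving with velocity $a(c)$. For small $\sigma$ it shows that the truncation does not change the solutions at time $T$ on $D_r+Ta(c)$. Taking $\sigma=3\ve/c_1$ again gives the lower bound in \eqref{est-cpt}.
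\end{proof}

\end{document}
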